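# Inverse Scattering at a Fixed Energy on Ends Which Open Faster than a Cone

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recovery of a magnetic field and an electric potential from the scattering matrix at one positive energy, on a manifold of dimension $n\ge3$ with ends $dr^2+r^{2a}h$. It is shown that for every $a>1$ both are determined on the whole manifold, in the class of smooth potentials of size $O(r^{-2a})$. No exponential decay, analyticity or smallness is needed, and the cross-section and the compact part are arbitrary. For $a=1$ the statement is false, even for Schwartz potentials.

## 1. Introduction

In this paper we show that, on ends which open faster than a cone, one energy determines the magnetic field and the electric potential themselves, and not only their asymptotics.

Let $(M,g)$ be a connected Riemannian manifold of dimension $n\ge3$ which, outside a compact set, is $(r_0,\infty)\times Y$ with
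$$g=dr^2+r^{2a}h,\qquad a>1 .$$
Here $(Y,h)$ is any closed Riemannian manifold. Let $A$ be a smooth real one-form and $V$ a smooth real function with
$$|\nabla^jA|_g+|\nabla^jV|_g=O(r^{-2a})\quad\text{for all } j, \tag{1.1}$$
and put $H=(d+iA)^*(d+iA)+V$. If $\lambda>0$ and $\varphi$ is a finite combination of eigenfunctions of $Y$, then $(H-\lambda^2)u=0$ has a unique solution with
$$u\sim r^{-a(n-1)/2}\big(e^{-i\lambda r}\varphi+e^{i\lambda r}S(\lambda)\varphi\big), \tag{1.2}$$
in the sense given in section 2. This defines the scattering matrix $S(\lambda)$. We prove

**Theorem 1.1.** *Let $(A_1,V_1)$ and $(A_2,V_2)$ satisfy (1.1), and suppose that $S_1(\lambda)=S_2(\lambda)$ for one $\lambda>0$. Then $V_1=V_2$, and there is a smooth map $c:M\to S^1$, tending to $1$ at infinity, with $A_2-A_1=dc/(ic)$. In particular $dA_1=dA_2$.*

The condition $a>1$ cannot be relaxed to $a\geq1$. Grinevich and Novikov [GN] found non-zero real radial Schwartz potentials in the plane with the free scattering matrix at a given energy. These are also transparent in $\mathbb R^n$ for all even $n$, since the radial equation for angular momentum $l$ in $\mathbb R^n$ is the planar one for $l+(n-2)/2$. By contrast, Theorem 1.1 applies to $\mathbb R^n$ with $g=dr^2+r^{2+\epsilon}d\omega^2$ near infinity, for any $\epsilon>0$. We stress that the metric is taken as known.

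For $a=1$, Joshi and Sá Barreto [JS1, JS2], building on Melrose and Zworski [MZ], recovered the asymptotic expansions of the potential and the magnetic field from the symbol of $S(\lambda)$. Their class is that of classical symbols of order $-2$, the limit of (1.1) as $a\to1$. The global results in $\mathbb R^n$ assume exponential decay, as in Novikov [N], Eskin and Ralston [ER] and Päivärinta, Salo and Uhlmann [PäSU], or convergence of the expansions, as in Weder [W]. On asymptotically hyperbolic manifolds one energy gives the Taylor series at infinity [JS3], and there are global results for separable metrics [DKN, G]. Isozaki and Lassas [IL] treat ends of polynomial growth using all energies. For the compact Calderón problem, recent preprints recover a smooth metric and a connection at zero frequency [O1, O2], and a potential on a given manifold [CJLT].

For $a>1$ the end is conformally a finite collar, on which the energy becomes a potential blowing up faster than the inverse square of the distance to the boundary. We study the map $T$ sending a solution of the second equation to the solution of the first with the same asymptotics, and show that it is a multiplication operator.

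The plan of sections 3–5 is due to [O1]: construct a transfer functional by a cross theorem, shrink the spheres which carry it, and estimate its density by spherical harmonics. We prove the versions that we need. In our setting they lose factors exponential in $r$, and so show only that $T$ is a local operator of possibly infinite order. The new step, in section 6, combines an estimate which is uniform across the turning points with an iteration of Levinson type (compare Logunov [L]). Each application lowers the growth order of $T$ by a fixed amount. The theorem is deduced in section 7.

## 2. Reducing to a Compact Manifold

In this section, we compactify, prove a unique continuation estimate at the boundary, and restate the hypothesis on the scattering matrices.

Let $G>0$ be smooth and equal to $r^a$ on the end, and put $\bar g=G^{-2}g$ and $x=r^{1-a}/(a-1)$. Then $\bar g=dx^2+h$ on the end, and adding $Y$ at $x=0$ gives a compact manifold $N$. From now on norms, balls $B(z,s)$ and the positive Laplacian $\Delta$ refer to $\bar g$, and $\|\cdot\|_O$ is the norm of $L^2(O)$. We have
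$$P=G^{\frac{n+2}2}(H-\lambda^2)G^{-\frac{n-2}2}=\Delta-Q+B\cdot\nabla+q, \tag{2.1}$$
where $Q\ge1$ and, near the boundary,
$$Q=Q_0-c_0x^{-2},\qquad Q_0=c_1x^{-b},\qquad b=\frac{2a}{a-1}>2,\qquad c_1>0 .$$
By (1.1), $|B|\le CQ^{-1/2}$, $q$ is bounded, and each derivative of $B$ and $q$ is bounded by a power of $1/x$. We call this the *singular case*.

We shall also meet a *regular case*. There $N$ is a smooth compact connected domain in $M$, we put $Q=0$ by including it in $q$, and $P_1=P_2$ near $\partial N$. In both cases $\bar g=dx^2+h(x)$ in a collar. For $p\in\partial N$ let $D(p,s)=\{0\le x<s,\ \operatorname{dist}(y,p)<s\}$. A constant is *geometric* if it depends only on $(N,\bar g)$, and does so locally uniformly.

Below $P$ is $P_1$, $P_2$ or one of their transposes. Let $\mathcal D$ be the closure of $C_c^\infty(N^\circ)$ in the norm $\|v\|_{H^1}+\|Pv\|$. It is the same for all four operators.

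**Lemma 2.1.** *For $v\in\mathcal D$ we have $\|v\|_{H^1}+\|Q^{1/2}v\|\le C\|Pv\|$. Moreover*
$$\|v\|_{H^1(O)}\le L\,\|Pv\|_{O'}^{\theta}\|Pv\|^{1-\theta}, \tag{2.2}$$
*with a geometric $\theta>0$, in the following situations.*

*(a) $O'=D(p,s)$ and $O=D(p,cs)$, with $s,c$ small. Here $L=s^{-C}$, and $\theta\to1$ as $c\to0$, uniformly in $s$.*

*(b) $O'$ is open, connected and meets $\partial N$, and $\bar O\subset O'$. If the sets come from fixed ones by a dilation by $s$ about a boundary point, then $\theta$ is independent of $s$ and $L=\exp(s^{-C})$.*

*Proof.* Dilate by $1/s$ about $p$. The metric becomes nearly Euclidean, $B$ and $q$ stay bounded, and $-Q'\ge Q\ge0$. On $D(0,1/4)$ take $\phi=-x+x^2-\epsilon|y|^2$. Let $\mathcal L=e^{\tau\phi}(Q-\Delta)e^{-\tau\phi}$, with symmetric part $\mathcal S=Q-\Delta+\tau^2|\nabla\phi|^2$. For compactly supported $w$, the commutator of the symmetric and antisymmetric parts gives
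$$\|\mathcal Lw\|^2\ge\|\mathcal Sw\|^2+\int4\tau\phi''(\nabla w,\nabla\bar w)+\big(4\tau^3\phi''(\nabla\phi,\nabla\phi)+2\tau\nabla\phi\cdot\nabla Q-C\tau\big)|w|^2 .$$
We have $\phi''\ge2dx^2-C\epsilon$, $|\partial_x\phi|\ge1/2$ and $2\nabla\phi\cdot\nabla Q\ge Q$. Also $\|\nabla w\|^2=\int(Q+\tau^2|\nabla\phi|^2)|w|^2-\langle\mathcal Sw,w\rangle$. So for small $\epsilon$ and large $\tau$,
$$\tau\int|\nabla w|^2+(\tau^2+Q)|w|^2\le C\|\mathcal Lw\|^2 ,$$
and the terms $B\cdot\nabla+q$ can be absorbed.

The function $\phi$ has a strict maximum $0$ at the origin. Cutting off and optimizing in $\tau$ gives (a), with $\|v\|_{H^1}+\|Pv\|$ in place of the last $\|Pv\|$. The interior three-ball inequality then gives (b) in the same form. Its exponents depend only on the principal part, and its constants are at most exponential in a power of the bounds on the coefficients.

Taking $O=O'=N$ gives $\|v\|_{H^1}\le C\|Pv\|$, and hence (2.2). The bound on $Q^{1/2}v$ comes from the last display with $\tau$ fixed. ∎

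In particular, a solution which is locally in $\mathcal D$ on a connected open set meeting $\partial N$ vanishes there. We refer to this, as well as to its interior version, as unique continuation.

Put $W=P_1-P_2$ and $\mathcal H=\{u\in L^2(N):P_2u=0\}$. In the singular case, pair $Pu$ with $\chi^2Q^{-1}\bar u$, where $\chi$ cuts off the boundary and $|\nabla\chi|\le C/x\le CQ^{1/2}$. This gives
$$\|Q^{-1/2}\nabla u\|\le C(\|u\|+\|Pu\|), \tag{2.3}$$
together with its local versions. Thus $W:\mathcal H\to L^2$ is bounded in both cases.

For the rest of the section we are in the singular case. Fix a large $\nu_0$ and put $P_0=\Delta+\nu_0^2-Q$. On the eigenfunctions of $Y$ it acts as $-\partial_x^2+\nu^2-Q$, with $\nu\ge\nu_0$. Let
$$I_\nu(x)=\int_0^x(\nu^2-Q_0)_+^{1/2},\qquad M_\nu=\min\big(|\nu^2-Q_0|^{-1/4},\,x^{1/2}\big).$$
With $x=\nu^{-2/b}t$ the homogeneous equation is $w''=\big(\nu^{2-4/b}(1-c_1t^{-b})-c_0't^{-2}\big)w$, where $c_0'=-c_0$. It has one simple turning point, and as $b>2$ its error-control function has bounded variation on $(0,\infty)$. The uniform Airy approximation [Ol, Ch. 11, Theorem 3.1] therefore gives solutions $w_\pm$ of Wronskian one with
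$$|w_\pm|\le CM_\nu e^{\pm I_\nu}, \tag{2.4}$$
where $C$ is independent of $\nu$. We may take $w_+$ to be outgoing, that is, asymptotic to a multiple of $Q_0^{-1/4}e^{i\lambda r}$.

**Proposition 2.1.** *The solutions (1.2) exist and are unique. If $S_1(\lambda)=S_2(\lambda)$, then*
$$W\mathcal H\subset P_1\mathcal D, \tag{2.5}$$
*and the same holds with $P_1$ and $P_2$ exchanged.*

*Proof.* Let $u,Pu\in L^2$. By (2.3), each Fourier coefficient $u_j(x)$ solves the ordinary differential equation with a right side in $L^2$. All homogeneous solutions are in $L^2$, so
$$u_j=cQ_0^{-1/4}\big(e^{-i\lambda r}u_j^-+e^{i\lambda r}u_j^++o(1)\big).$$
This is the meaning of (1.2). The Fourier series converges in the graph norm. Hence $\mathcal D$ is the subspace on which $u^\pm=0$, and Green's formula holds with a boundary term which is a non-zero multiple of $\langle u^+,u'^+\rangle-\langle u^-,u'^-\rangle$.

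Restrict $P$ to $\{u^-=0\}$. It is injective by Green's formula and Lemma 2.1. By (2.4), the outgoing Green's kernel of the mode $\nu$ has Hilbert–Schmidt norm at most $C\int M_\nu^2$, which tends to zero. So the domain embeds compactly in $L^2$ and the range is closed. The adjoint is contained in the restriction to $\{u^+=0\}$, which has the same properties. Thus both restrictions are invertible, and this gives (1.2).

If $S_1=S_2$ and $u_1,u_2$ have the same data $\varphi$, then $u_2-u_1\in\mathcal D$ and $P_1(u_2-u_1)=Wu_2$. As $P_1\mathcal D$ is closed, it remains to see that the $u_2$ are dense in $\mathcal H$. If $f$ is orthogonal to them, solve $P_2k=f$ with $k^+=0$. Green's formula gives $k^-=0$. So $k\in\mathcal D$, and $f$ is orthogonal to $\mathcal H$. ∎

## 3. Constructing the Transfer Operator

In this section, we show that near the boundary the transfer of solutions is local on a scale comparable to the distance to the boundary.

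We assume (2.5) and its reverse from now on. For $u\in\mathcal H$ define $\ell u\in\mathcal D$ by
$$P_1\ell u=Wu, \tag{3.1}$$
and put $Tu=u-\ell u$, so that $P_1Tu=0$. In the regular case we also assume that $\ell u$, and its analogue with the operators exchanged, vanish in some fixed collar.

We say that the functional $\ell_z(u)=(\ell u)(z)$ is *carried by $O$ with constant $L$* if $|\ell_z(u)|\le L\|u\|_O$ for all $u\in\mathcal H$. Equivalently, it is represented by a function supported in $\bar O$ of norm at most $L$.

By Lemma 2.1, $f\in L^2$ annihilates $\mathcal H$ if and only if $f=P_2^tk$ with $k\in\mathcal D$. Suppose $f$ is supported in a compact set, every component of whose complement meets $\partial N$. Then $k$ is supported there too. This gives Runge's theorem: a solution defined near such a set is a limit there of elements of $\mathcal H$. So once the $\ell_z$ are carried by balls, they act on local solutions, and (3.1) persists.

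We shall shrink carriers as follows. If $f$ represents $\ell_z$, and we can solve $P_2^tk=f$ outside a set with $k$ locally in $\mathcal D$, then $f-P_2^t(\zeta k)$ also represents $\ell_z$ for a cutoff $\zeta$. It is supported near that set.

**Lemma 3.1.** *Let $f$, with $\|f\|\le L_1$, satisfy $|\int fu|\le L_1\|u\|_{O_1}^{\theta_1}\|u\|^{1-\theta_1}$ on $\mathcal H$. Suppose (2.2) holds for $P_2^t$, with $O'\cap O_1=\emptyset$ and $\theta+\theta_1>1$. Then $P_2^tk=f$ has a solution on $O$, locally in $\mathcal D$, with $\|k\|_{H^1(O)}\le C(1+L)L_1$.*

*Proof.* For $j\ge0$ we have $|\int fu|\le L_1(e^{(1-\theta_1)j}\|u\|_{O_1}+e^{-\theta_1j}\|u\|)$. By Hahn–Banach there are representatives $f_j$ with $\|f_j\|\le2L_1e^{(1-\theta_1)j}$ and $\|f_j\|_{O'}\le L_1e^{-\theta_1j}$. Write $f-f_j=P_2^tk_j$. By (2.2),
$$\|k_{j+1}-k_j\|_{H^1(O)}\le CLL_1e^{(1-\theta-\theta_1)j},$$
so the $k_j$ converge on $O$. ∎

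**Proposition 3.1.** *There are geometric constants $R,x_0$ such that, for $x=x(z)<x_0$, the functional $\ell_z$ is carried by the ball of radius $R$ about $z$ in the metric $\bar g/x^2$, with constant $\exp(x^{-C})$. Also, for each small $s$ there is $c>0$ with*
$$\|\ell u\|_{H^1(D(p,cs))}\le C_s\|u\|_{D(p,4s)}. \tag{3.2}$$

*Proof.* Let $p$ be the boundary point below $z$, and let $f$ represent $\ell_z$ with $\|f\|\le x^{-C}$. Lemma 2.1 applied to (3.1), together with (2.3) and interior regularity, gives estimates of the form assumed in Lemma 3.1. We use that lemma in two ways.

First take $O_1=D(p,s)$, $O=D(p,8s)\setminus\overline{D(p,3s)}$ and $O'=D(p,9s)\setminus\overline{D(p,2s)}$. The exponent $\theta$ is independent of $s$, while $\theta_1\to1$ as $x/s\to0$. So the lemma applies for $C_1x\le s\le s_0$. For $s=s_0$ we may replace the outer boxes by $N$.

Next let $p'$ be a boundary point within $4C_1x$ of $p$. Take $O_1=D(p,5C_1x)\setminus\overline{D(p',x/2)}$, $O'=D(p',x/4)$ and $O=D(p',cx)$. Now $\theta_1$ is independent of $x$, and $\theta\to1$ as $c\to0$. So the lemma applies for a small geometric $c$.

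Every component of the intersection of two of the sets $O$ meets $\partial N$, so the solutions $k$ agree on overlaps. The sets $O$ cover the complement of a ball of fixed radius in $\bar g/x^2$. Cutting off $k$ gives the first claim.

For (3.2), apply the first argument, at the fixed scale $s$ and with outer boxes $N$, to the functionals $u\mapsto(\ell u,\varphi)_{H^1(D(p,cs))}$. ∎

## 4. Shrinking the Carriers

In this section, we shrink the carriers to points while keeping track of the constants. We say that $\ell$ has *order $\kappa$* on a collar if, locally uniformly in its interior, $\ell_z$ is carried by $B(z,s)$ with constant $s^{-C}\exp(Cs^{-\kappa})$ for all small $s$. Order $0$ thus means a polynomial bound.

**Lemma 4.1.** *Let $\hat g$ be conformal to $\bar g$. Suppose $\hat B(z_0,3)\subset N^\circ$ is a normal ball on which $\hat g$ and its inverse are bounded by $C_0$ in $C^{10}$, and the sectional curvatures are at most $-\epsilon$, where $0<\epsilon\le1/2$. Let $\Lambda\ge1/\epsilon$ bound the conformal factor, its inverse and the coefficients of the $P_j$, with finitely many derivatives.*

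*If $\ell_z$ is carried by $\hat B(z,1)$ with constant $L\ge1$ for all $z\in\hat B(z_0,1)$, then $\ell_{z_0}$ is carried by $\hat B(z_0,1-\epsilon^C)$ with constant $L\exp(\Lambda^C)$. Here $C$ depends only on $C_0$ and $n$.*

*Proof.* Let $w_0$ be at distance one from $z_0$. Take normal coordinates $\xi$ at $z_0$ and $\eta$ at $w_0$, with the first axes along the geodesic from $z_0$ to $w_0$. The second variation formula gives
$$d(z,w)\ge1+\eta_1-\xi_1+\tfrac\epsilon8(|\xi'|^2+|\eta'|^2)-C(|\xi|+|\eta|)^3 .$$
With $\epsilon'=\epsilon/24$ put
$$\phi_1=-\xi_1+\epsilon'(2|\xi'|^2-\xi_1^2),\qquad\phi_2=\eta_1+\epsilon'(2|\eta'|^2-\eta_1^2).$$
For $|\xi|,|\eta|\le\rho=c\epsilon$ we have
$$\phi_1(z)+\phi_2(w)\le d(z,w)-1-\tfrac{\epsilon'}2(|\xi|^2+|\eta|^2). \tag{4.1}$$
There both functions satisfy Hörmander's condition with a margin comparable to $\epsilon$:
$$\phi''(\nabla\phi,\nabla\phi)+\phi''(\zeta,\zeta)>0\quad\text{for }\zeta\perp\nabla\phi,\ |\zeta|=|\nabla\phi| .$$
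So the usual elliptic Carleman estimates [H, Ch. 28] hold for the weights $e^{\tau\phi_j}$ when $\tau\ge\Lambda^C$, with constants $\Lambda^C$.

Let $\gamma=\epsilon'\rho^2/32$, $\rho_1=\gamma/4$ and $\Omega=\hat B(z_0,1+\rho_1)$. By (4.1), $\phi_2<-\gamma$ on $\Omega\cap\{\rho/2\le|\eta|\le\rho\}$. On $\Omega$ put $\tilde\phi=\max(\phi_2,-\gamma)$ for $|\eta|<\rho$, and $\tilde\phi=-\gamma$ elsewhere. If $|\xi|\le\rho_1$ and $w\in\hat B(z,1)$, then $\phi_1(z)+\tilde\phi(w)\le-\epsilon'|\xi|^2/2$.

So if $u\in\mathcal H$ and $\|e^{-\tau\tilde\phi}u\|_\Omega=1$, then for $|\xi|\le\rho_1$,
$$e^{\tau\phi_1}|\ell u|\le Le^{-\tau\epsilon'|\xi|^2/2},\qquad e^{\tau\phi_1}|Wu|\le\Lambda^Ce^{-\tau\gamma/2}.$$
Apply the Carleman estimate for $P_1$ to a cutoff of $\ell u$. With interior regularity this gives $|\ell_{z_0}(u)|\le L\Lambda^Ce^{-\delta\tau}$, where $\delta=\epsilon^C$.

Hence $\ell_{z_0}$ has representatives $f_\tau$ supported in $\bar\Omega$, with $\|e^{\tau\tilde\phi}f_\tau\|\le L\Lambda^Ce^{-\delta\tau}$. Fix a representative $f$ supported in the closed unit ball and write $f-f_\tau=P_2^tk_\tau$. The $k_\tau$ are supported in $\bar\Omega$, and
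$$\|k_{\tau+1}-k_\tau\|_{H^1}\le L\Lambda^Ce^{(\gamma-\delta)\tau}.$$
Cut off where $\rho/2\le|\eta|\le\rho$ and use the Carleman estimate for $P_2^t$. We obtain
$$\|e^{\tau\phi_2}(k_{\tau+1}-k_\tau)\|_{H^1(|\eta|<\rho/2)}\le L\Lambda^Ce^{-\delta\tau}.$$

So the $k_\tau$ converge where $\phi_2>-\delta/2$ and $|\eta|<\rho/2$. The limit solves $P_2^tk=f$ and has norm at most $L\exp(\Lambda^C)$. In polar coordinates about $z_0$, this set contains a box of angular width $c\delta$ about $w_0$, with radii from $1-c\delta$ to $1+2\rho_1$. By unique continuation $k$ vanishes on the part of the box outside the unit ball. For the same reason the solutions for different $w_0$ agree. Patching them and cutting off proves the lemma. ∎

We need suitable conformal metrics $e^{2\psi(x)}\bar g$. On a plane where $|dx|^2=\cos^2\vartheta$, the curvature of such a metric is
$$-e^{-2\psi}\big(\psi''\cos^2\vartheta+\psi'^2\sin^2\vartheta+O(1+|\psi'|)\big).$$
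So in a collar of geometric width, and for $K$ above a geometric constant,
$$-\psi'\ge K\ \text{ and }\ \psi''\ge|\psi'|/2x\quad\text{imply curvature}\le-Ke^{-2\psi}. \tag{4.2}$$

For $\mu\ge0$ and $t\le1$ let
$$E_\mu(t)=1+\int_0^\mu s^{19}e^{st}\,ds .$$
It is increasing and log-convex in $t$. It is bounded with all its derivatives for $t\le-1$, uniformly in $\mu$. Moreover
$$|(\log E_\mu)^{(j)}|\le C_jE_\mu^{j/20}. \tag{4.3}$$
Indeed, for $t\ge-1/\mu$ we have $E_\mu\ge c\mu^{20}$ and $E_\mu^{(j)}\le\mu^jE_\mu$. For $t<-1/\mu$ we have $E_\mu\ge c|t|^{-20}$ and $E_\mu^{(j)}\le C_j|t|^{-20-j}$.

**Proposition 4.1.** *The functional $\ell$ has finite order on a collar of geometric width.*

*Proof.* Choose $\epsilon_1$ small, and then $\epsilon_0$ much smaller. Apply Lemma 4.1 finitely many times to the metrics $\bar g/(sx)^2$, with $\epsilon_0\le s\le R$. This replaces $R$ by $\epsilon_0$ in Proposition 3.1, on a collar $x\le2x_1$ of geometric width.

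Put $\phi=1-2(x/x_1)^{1/2}$ and
$$\rho_\mu=\epsilon_1(xx_1)^{1/2}/E_\mu(\phi),\qquad\hat g_\mu=\bar g/\rho_\mu^2 .$$
We claim that $\ell_z$ is carried by $\hat B_\mu(z,1)$ for all $\mu$. Outside the set $\Theta_\mu=\{\rho_\mu\le4\epsilon_0x\}$ this ball contains the carrier just found. The set $\Theta_0$ is empty, and $\Theta_\mu\subset\{x<x_1\}$ for all $\mu$.

Near $\Theta_\mu$, (4.3) gives $\rho_\mu^j|\partial_x^j\log\rho_\mu|\le C_j(\epsilon_0+\epsilon_1)^j$. So $\hat g_\mu$ has bounded geometry there, and its curvature is at most $-\rho_\mu^2$ by (4.2). Also $x$ and $\rho_\mu$ are at least $e^{-C(1+\mu)}$ there, and $|\partial_\mu\log\rho_\mu|\le e^{C(1+\mu)}$.

Lemma 4.1 therefore lets us increase $\mu$ by $e^{-C(1+\mu)}$, multiplying the constant by $\exp(e^{C(1+\mu)})$. The claim follows, with a constant of this same form on $\Theta_\mu$. For $x\le x_1/16$ we have $\rho_\mu\le Ce^{-\mu/2}$, and this proves the proposition. ∎

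## 5. Estimating on the Sphere Bundle

In this section, we show that bounds for $\ell$ near the boundary propagate inwards with only a polynomial loss.

**Proposition 5.1.** *(i) In the regular case $\ell$ has order $0$ on a collar of geometric width.*

*(ii) In the singular case there is $c>0$ with the following property. Suppose that for some $\kappa>0$, whenever $x=x(z)$ is small and $s\le x^b$,*
$$\ell_z\ \text{is carried by }B(z,s)\text{ with constant }s^{-C}\exp(Cx^{1+\kappa}s^{-\kappa}). \tag{5.1}$$
*Then $\ell$ has order $\max(\kappa-c/2,0)$ on some collar.*

*Proof.* Let $\ell$ have finite order on $x<3x_2$, with $x_2$ geometric. Put
$$\phi=1-2(x/x_2)^{1/2},\qquad\psi=K'+K\phi+\log E_\mu(\phi),\qquad\rho=e^{-\psi},\qquad\hat g=\bar g/\rho^2 .$$
We choose $K$ large and then $K'$ large, both independently of $\mu$. We work on $\epsilon\le x\le2x_2$. In the singular case $\epsilon=e^{-c\mu}$. In the regular case $\epsilon$ is fixed, and so small that $\ell=0$ for $x\le4\epsilon$.

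On this region $x^{-1}\le C\rho^{-2c}$. The curvature of $\hat g$ is at most $-K\rho^2$, and $\sup\rho\to0$ as $K'\to\infty$. Until the last step, derivatives and norms refer to $\hat g$.

Let $\omega=\rho^{9/10}$. We say that a tensor has *size $\omega^i$* if its $j$-th covariant derivative is $O(\omega^{i+j})$. We use the same term for the seminorms of a family of operators on the fibres of the tangent or unit sphere bundle. Only finitely many derivatives and seminorms are needed, their number depending on $n$.

By (4.3), if $c$ is small, the curvature has size $\omega^2$, and
$$-\rho^2P_2=(\nabla+\beta)\cdot(\nabla+\beta)+\hat q,\qquad\rho^2W=w_1\cdot(\nabla+\beta)+w_0 .$$
Here $\beta$ has size $\omega$, while $\hat q$ and $w_0$ have size $\omega^2$. Also $|w_1|\le C_W\rho$, with $C_W$ independent of $K$ and $K'$.

*The equation for the density.* For a solution $u$ put $\tilde u(z,v)=e^{\beta_z(v)}u(\exp_zv)$, for $|v|\le1$. Let $\nabla$ denote the horizontal derivative. Then
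$$(\nabla_i+\beta_i)\tilde u=\partial_{v_i}\tilde u+R_i\tilde u,\qquad\sum\partial_{v_i}^2\tilde u=R_0\tilde u, \tag{5.2}$$
where $R_i$ and $R_0$ are differential operators in $v$ of size $\omega^2$, and of orders one and two respectively. Indeed, the horizontal and vertical differentials of $\exp$ differ by curvature terms, and the exponential factor removes $\beta$ at the centre.

In particular the Dirichlet problem in the unit ball is a small perturbation of the Euclidean one. On the unit sphere, each $\partial_v^\alpha\tilde u$ is therefore obtained from the boundary values by its Euclidean expression, plus a pseudo-differential operator of order $|\alpha|$ and size $\omega^2$.

As $\ell_z$ is carried by a smaller ball, there is a function $\sigma$ on the unit sphere bundle with
$$\ell_z(u)=\int_{|v|=1}\sigma(z,v)\,\tilde u(z,v)\,dv .$$
It is smooth, by interior regularity for (3.1) and for the Dirichlet problem.

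Let $\partial_i$ be the operator on the sphere given by differentiating the harmonic extension, and put $Z=\sum\partial_i^*\nabla_i$. Let $\Lambda$ act as $1+m$ on spherical harmonics of degree $m$. Insert the last formula in (3.1), differentiate under the integral, and use (5.2). The boundary values of solutions are dense, so
$$(\mathcal B+F')\sigma=\sigma_W,\qquad\mathcal B=\nabla\cdot\nabla+2Z+F_1\cdot\nabla+F_0 . \tag{5.3}$$
Here $\sigma_W$ is bounded, and $F_j$ is a fibre operator of order $2-j$ and size $\omega^2$. The term $F'$ comes from $w_1$, and satisfies $\|F'\sigma\|\le CC_W(\|\rho\nabla\sigma\|+\|\rho\Lambda\sigma\|)$.

*The estimate.* Let $\sigma$ now be any smooth compactly supported function, and put
$$\mathcal N^2=\|\Lambda^{1/2}\nabla\sigma\|^2+K\|\rho\Lambda^{3/2}\sigma\|^2 .$$
Let $X_\pm$ be the parts of the geodesic vector field which raise and lower the degree. On functions of degree $m$ we have $Z=(2m+n)X_+$ and $Z^*=-(2m+n-2)X_-$.

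The Pestov identity in degree $m$ [PaSU, §3], written with the full horizontal gradient, is
$$(2m+n)\|X_+\sigma\|^2=(2m+n-4)\|X_-\sigma\|^2+\|\nabla\sigma\|^2+\mathcal R .$$
Here $\mathcal R$ is minus the integral of the curvature form on $v$ and the vertical gradient of $\sigma$. Thus $\mathcal R\ge Km(m+n-2)\|\rho\sigma\|^2$, and
$$\|Z\sigma\|^2-\|Z^*\sigma\|^2=(2m+n)(\|\nabla\sigma\|^2+\mathcal R)-4\|X_-\sigma\|^2 .$$

For $m\ge1$ we use $\|X_-\sigma\|\le\|\nabla\sigma\|$ and $2m+n-4\ge1$. For $m=0$ we have $X_-\sigma=0$, and $K\|\rho\sigma\|^2\le C\|\nabla\sigma\|^2$. The latter is Hardy's inequality in $x$ for the weight $\rho^{2-n}$, whose logarithmic derivative is at most $-K$. As $[Z^*,Z]$ preserves the degree, we conclude that
$$\langle[Z^*,Z]\sigma,\sigma\rangle\ge c_n\mathcal N^2 .$$

The operator $\nabla$ commutes with $\partial_i$ and $\Lambda$, and $[\nabla_i,\nabla_j]$ is a vertical vector field of size $\omega^2$. A commutator of fibre operators loses one order. Expanding, we find
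$$[\mathcal B^*,\mathcal B]=4[Z^*,Z]+C_2\nabla^2+C_1\nabla+C_0 ,$$
where $C_j$ is a fibre operator of order $3-j$.

The operators $C_1$ and $C_2$ have size $\omega^2$. The operator $C_0$ has size $\omega^3$, because each of its terms contains either a horizontal derivative of a factor of size $\omega^2$, or two such factors. Integrate by parts once in the term with $C_2$. Since $\omega^3\le\rho^{2.7}$ and $\omega^2\le\rho^{1.8}$, the three remainders contribute $o(1)\mathcal N^2$ as $K'\to\infty$.

So $\|\mathcal B\sigma\|^2\ge\langle[\mathcal B^*,\mathcal B]\sigma,\sigma\rangle\ge c_n\mathcal N^2$. Also $\|F'\sigma\|\le CC_W(\sup\rho+K^{-1/2})\mathcal N$. With our choice of $K$ and $K'$ we get
$$\mathcal N\le C\|(\mathcal B+F')\sigma\|, \tag{5.4}$$
uniformly in $\mu$.

*Conclusion.* Apply (5.4) to the density, cut off in $[\epsilon,2\epsilon]$ and in $[x_2,2x_2]$. Near the second interval $\rho$ is bounded below uniformly in $\mu$, so the error there is bounded. In the regular case there is no error near the first.

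In the singular case $\rho=e^{-\mu+o(\mu)}$ and $x\le4e^{-c\mu}$ near the first interval. By (5.1) with $s=\rho/4$, and interior regularity, the error there is at most
$$L_\mu=\exp\big(C\mu+Ce^{(\kappa-c)\mu}\big).$$
In the regular case put $L_\mu=e^{C\mu}$. Thus the density has $L^2$ norm at most $e^{C\mu}L_\mu$ on $2\epsilon\le x\le x_2$.

Interior regularity for (3.1) now shows that $\ell_z$ is carried by $B(z,4\rho)$, with constant $e^{C\mu}L_\mu$, for $4\epsilon\le x\le x_2/16$. There $\rho\le Ce^{-\mu\phi}$ and $\phi\ge1/2$, which gives (i). Since $\phi\to1$ as $x\to0$, it also gives (ii). ∎

## 6. Crossing the Turning Points

In this section, we prove (5.1). We are in the singular case throughout. The weights $e^{\pm I_\tau}$ are constant in the region where waves of angular frequency $\tau$ oscillate, and can be used with either sign.

**Lemma 6.1.** *If $x_3$ is small, $\tau$ is large, and $v\in\mathcal D$ is supported in $x\le x_3$, then*
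$$\|e^{\pm I_\tau}v\|\le C\|e^{\pm I_\tau}Pv\| ,$$
*with $C$ independent of $\tau$.*

*Proof.* Let $p=\tau+Q_0^{1/2}$ and $\Phi=\pm I_\tau$. We first show that, for compactly supported $v$,
$$\|p^{1/2}e^\Phi v\|\le Cx_3\|p^{-1/2}e^\Phi P_0v\| . \tag{6.1}$$
We may work in one mode $\nu$, and recover $v$ from $P_0v$ by any fundamental solution.

If $\nu\ge\tau$, use $w_+(\min(x,x'))\,w_-(\max(x,x'))$. If $\nu<\tau$, use the Volterra kernel which integrates from the side where $\Phi$ is larger. By (2.4), in both cases the kernel to be bounded on $L^2$ is at most
$$C\,(p^{1/2}M_\nu)(x)\,(p^{1/2}M_\nu)(x')\,\exp\Big(-\Big|\int_x^{x'}|I_\nu'-I_\tau'|\Big|\Big).$$

If $\nu\ge\tau/2$, then $pM_\nu^2\le2(\nu+Q_0^{1/2})|\nu^2-Q_0|^{-1/2}$. In the variable $\nu^{2/b}x$ this is a fixed function, bounded except for an integrable singularity. So its integral over $(0,x_3)$ is at most $Cx_3$, which bounds the Hilbert–Schmidt norm.

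If $\nu<\tau/2$, split the interval at the point where $Q_0=\tau^2/2$. On the side nearer the boundary $pM_\nu^2\le C$. On the other side $pM_\nu^2\le C\tau x_3$ and $I_\tau'-I_\nu'\ge\tau/2$. Schur's test applies to the block with both variables on the second side, and the Hilbert–Schmidt norm to the other three. Each block has norm at most $Cx_3$. This proves (6.1).

As $|\Phi'|\le p$ and $|p'|\le Cp^2$, integration by parts gives
$$\|p^{-1/2}e^\Phi\nabla v\|\le C\|p^{1/2}e^\Phi v\|+C\|p^{-3/2}e^\Phi P_0v\| .$$
The operator $P-P_0$ is of first order with bounded coefficients. It can therefore be absorbed in (6.1) when $x_3$ is small and $\tau$ is large. ∎

**Proposition 6.1.** *If $\ell$ has order $\kappa>0$ on some collar, then (5.1) holds.*

*Proof.* Let $\mathcal C=\{x<x_3\}$ lie well inside that collar. If $u\in L^2(\mathcal C)$ solves $P_2u=0$, then $\ell u$ is defined on $\mathcal C$ and satisfies (3.1). It is locally in $\mathcal D$, by (3.2) and Runge's theorem.

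*Step 1: radial weights.* Let $\Phi=\pm I_\tau$ and $\gamma=\kappa/(1+\kappa)$, and suppose $\|e^{-\Phi}u\|_{\mathcal C}=1$. Let $\chi(x)$ equal one for $x\le x_3/2$ and vanish for $x\ge3x_3/4$.

Use the carriers of radius $\tau^{-1/(1+\kappa)}$. They show that $e^{-\Phi}\ell u$ and $e^{-\Phi}\nabla\ell u$ are at most $e^{C\tau^\gamma}$ on the support of $d\chi$. Also $\|e^{-\Phi}\chi Wu\|\le C\tau$, by the weighted form of (2.3).

Put $\tilde\Phi=\pm I_{\tau\pm t}$, with $t=C'\tau^\gamma$. The derivative $\partial_\tau I_\tau(x)$ is the integral of $(1-Q_0/\tau^2)^{-1/2}$ from the turning point to $x$. Hence $0\le\tilde\Phi-\Phi\le Ctx$ everywhere, and $\tilde\Phi-\Phi\ge tx_3/4$ on the support of $d\chi$.

For $C'$ large, Lemma 6.1 with the weight $e^{-\tilde\Phi}$ gives $\|e^{-\tilde\Phi}\chi\ell u\|\le C\tau$. By interior regularity, for $x=x(z)<x_3/4$ and all $\tau\ge\tau_0$,
$$|\ell_z(u)|\le(\tau/x)^Ce^{Cx\tau^\gamma}\|e^{\Phi(z)-\Phi}u\|_{\mathcal C}. \tag{6.2}$$
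The gain is the factor $x$ in the exponent.

*Step 2: bounds off a slab.* Fix $z$. By (6.2) with $\tau=\tau_0$, the functional $\ell_z$ is represented on solutions in $\mathcal C$ by some $f$ with $\|f\|\le x^{-C}$. It also has representatives $f^s$ supported in $\overline{B(z,s)}$.

By duality on $\mathcal C$ we have $f-f^s=P_2^tk^s$, with $k^s\in\mathcal D$ supported in $\bar{\mathcal C}$. By unique continuation the $k^s$ define a single solution of $P_2^tk=f$ on $\mathcal C\setminus\{z\}$. Put
$$m(s)=\log\big(2+\|k\|_{\mathcal C\setminus B(z,s)}\big).$$
The hypothesis gives $m(s)\le C_zs^{-\kappa}$.

For each sign, (6.2) gives representatives $f_\tau$ with $\|e^{\Phi-\Phi(z)}f_\tau\|\le(\tau/x)^Ce^{Cx\tau^\gamma}$. Write $f-f_\tau=P_2^tk_\tau$. By Lemma 6.1, $k_{\tau+1}-k_\tau$ satisfies the same bound.

Let $s\le x^b$. Since $I_\tau'\ge\tau-Q_0^{1/2}$, we have $\Phi(w)-\Phi(z)\ge\tau s-C$ on the set $\{\pm(x(w)-x)>s\}$. So the $k_\tau$ converge there, and by unique continuation their limit is $k$. Summing over $\tau$, and using $1/(1-\gamma)=1+\kappa$, we get
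$$\log\big(2+\|k\|_{\{|x(w)-x|>s\}}\big)\le J(s):=C\log(1/s)+Cx^{1+\kappa}s^{-\kappa}. \tag{6.3}$$

*Step 3: filling in the slab.* Let $\eta$ be small. Cover the set $\{|x(w)-x|\le\eta s\}\setminus B(z,s)$ by $O(s^{-n})$ balls of radius $10\eta s$. We choose them so that the concentric balls of radius $\eta s$ lie in $\{|x(w)-x|>\eta s\}$, and those of radius $20\eta s$ avoid $B(z,(1-30\eta)s)$.

As $s\le x^b$, the coefficients of $P_2^t$ rescaled to these balls are uniformly bounded. So the three-ball inequality holds with an exponent $\theta>0$ independent of $\eta$, $s$ and $z$. With (6.3), and after enlarging the constant in $J$, it gives
$$m(s)\le(1-\theta)\,m\big((1-30\eta)s\big)+J(\eta s).$$
Choose $\eta$ so that $(1-\theta)(1-30\eta)^{-\kappa}<1$, and iterate. The remainder tends to zero because $m(s)\le C_zs^{-\kappa}$. Hence $m(s)\le CJ(s)$, with $C$ independent of $z$. Cutting off $k$ now gives (5.1). ∎

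## 7. Recovering the Potentials

In this section, we show that $T$ is a multiplication operator, first near the boundary and then everywhere.

**Proposition 7.1.** *On some collar, $T$ is multiplication by a smooth nowhere vanishing function $c$, and there*
$$dc=ic(A_2-A_1),\qquad V_1=V_2 . \tag{7.1}$$
*In the regular case the width of the collar is geometric.*

*Proof.* The functional $\ell$ has order $0$ on a collar. In the regular case this is Proposition 5.1(i). In the singular case we start from Proposition 4.1 and apply Propositions 6.1 and 5.1(ii) finitely many times. The same is true of the inverse $T'$ of $T$, which is obtained by exchanging the two operators.

So, locally, $Tu(z)$ depends only on a jet of $u$ at $z$ of fixed finite order. Every jet which solves the equation formally at $z$ is the jet of a local solution, and hence, by Runge's theorem, of an element of $\mathcal H$. In local coordinates such jets are freely parametrized by the $\partial^\alpha u(z)$ with $\alpha_1\le1$. Thus
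$$T=\sum_{\alpha_1\le1}c_\alpha\partial^\alpha$$
on $\mathcal H$, the sum being finite. Evaluating on finitely many solutions whose jets form a basis shows that the $c_\alpha$ are smooth. The same holds for $T'$.

On a dense open set the orders of $T$ and $T'$ are locally constant. Their principal symbols are not divisible by $|\xi|^2$, which is irreducible because $n\ge3$. The operator $T'T-I$ annihilates all solutions, so its principal symbol is divisible by $|\xi|^2$. Hence both orders are zero on that set, and by continuity everywhere.

So $T=c$ and $T'=1/c$. The first order operator $P_1c-cP_2$ annihilates all solutions, and therefore vanishes. This is (7.1). ∎

*Proof of Theorem 1.1.* By Proposition 2.1 we may apply Proposition 7.1 in the singular case. By (7.1), $|c|$ is locally constant and $|dc|\le CQ^{-1/2}$. So $c=c_\infty+O(Q^{-1/2})$, with $c_\infty$ locally constant on $Y$.

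Near the boundary $(1-c)u=\ell u$, so Lemma 2.1 gives $Q^{1/2}(1-c_\infty)u\in L^2$ for all $u\in\mathcal H$. For the solution (1.2) with $\varphi=1$, the function $Q^{1/2}u$ is not square integrable near any component of $Y$. Hence $c_\infty=1$.

Let $\Omega\subset M$ be the open set of points near which $T$ is multiplication by a nowhere vanishing function. These functions are determined by $T$, so they define a smooth function $c$ on $\Omega$, which satisfies (7.1). We must show that $\Omega=M$.

Fix $z_*\in M$. Let $N_0$ be the complement of a thin collar whose closure lies in $\Omega$. Pushing a thin finger from $\partial N_0$ along an arc gives a smooth decreasing family $N_t$, $0\le t\le1$, of compact connected domains with $z_*\notin N_1$.

Suppose that the closure of $M\setminus N_t$ lies in $\Omega$. This set retracts onto the collar, so near it $c=e^{i\chi}$ for some smooth real function $\chi$ on $M$. Replace $P_1$ by $e^{-i\chi}P_1e^{i\chi}$ and $T$ by $e^{-i\chi}T$. Then $W$ and all the $\ell u$ are supported in a fixed compact subset of the interior of $N_t$.

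By Runge's theorem, an $L^2$ solution on $N_t$ is a limit of elements $u_j$ of $\mathcal H$ near that subset. By Lemma 2.1 the $\ell u_j$ converge in the space $\mathcal D$ of $N_t$. So (2.5) holds on $N_t$, with $\ell u$ vanishing near $\partial N_t$. The same is true with the operators exchanged.

We are therefore in the regular case on $N_t$. By Proposition 7.1, $\Omega$ contains a collar of $\partial N_t$ whose width is independent of $t$. After finitely many steps we reach $t=1$, and so $z_*\in\Omega$.

Thus (7.1) holds on all of $M$. As $|c|$ is constant and $c\to1$ at infinity, $c$ takes values in $S^1$. ∎
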